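# The Kenyon–Okounkov conjecture for lozenge tilings of arbitrary simply connected domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the height fluctuations of a uniformly random lozenge tiling of an arbitrary simply connected domain converge to the Gaussian free field on the liquid region, with Dirichlet boundary conditions, in the complex structure of the limit shape. We assume nothing about the regularity or microscopic form of the boundary, or about the geometry of the frozen region. The proof rests on an exact loop equation that holds in every domain.

## 1. Introduction

### 1.1. Results

Let $\mathbb T=\{(x,t):t\in\mathbb Z,\ x\in\mathbb Z+t/2\}$ be the triangular lattice, with edge vectors $(1,0)$ and $(\frac12,\pm1)$. For an edge $e$, let $\nabla_eH$ be the value of $H$ at its right endpoint minus the value at its left endpoint. A *height function* is an integer-valued function with all $\nabla_eH\in\{0,1\}$. It encodes a lozenge tiling, whose lozenges cover the slanted edges with $\nabla_eH=1$ and the horizontal edges with $\nabla_eH=0$.

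A *system* is a finite set $\Lambda\subset\mathbb T$ with prescribed values at its outer neighbours that extend to a height function on the triangles touching $\Lambda$. Let $H$ be a uniformly random extension. Put $\bar H=H-\mathbb EH$ on $\Lambda$ and $\bar H=0$ elsewhere. The system is *simple* if $\Lambda^c$ is connected. The tilings of a simply connected region form a simple system, with $\Lambda$ the set of interior vertices.

Let $\Omega\subset\mathbb R^2$ be bounded, open and connected. We consider systems $\Lambda_N$ such that:

- **(A1)** $N^{-1}\Lambda_N\to\overline\Omega$ and $N^{-1}\Lambda_N^c\to\mathbb R^2\setminus\Omega$ in Hausdorff distance.
- **(A2)** $N^{-1}\mathbb EH_N(N\,\cdot)\to\mathfrak h$ locally uniformly in $\Omega$.

After adding constants, (A2) always holds along a subsequence. It holds along the whole sequence in the usual setting of converging boundary heights [CKP].

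The limiting lozenge densities are $p_0=1-\mathfrak h_x$ and $p_\pm=\frac12\mathfrak h_x\pm\mathfrak h_t$. By [CKP], $\mathfrak h$ locally minimizes $\int\sigma(\nabla\mathfrak h)$, where $\sigma=\frac1\pi\sum_i\int_0^{\pi p_i}\log(2\sin\theta)\,d\theta$. By De Silva and Savin [DS, Theorem 1.3 and §4], $\mathfrak p=\min_ip_i$ has a continuous version on $\Omega$, and $\mathfrak h$ is smooth on the *liquid region* $L=\{\mathfrak p>0\}$.

On $L$ define the complex slope $z$ in the upper half-plane, and the function $v$, by
$$\arg z=\pi(1-p_0),\qquad \arg(1+z)=\pi p_+,\qquad v=\frac z{1+z}-\frac12 .$$
The Euler–Lagrange equation is the complex Burgers equation $z_t=vz_x$ [KO]. The Kenyon–Okounkov complex structure is the one whose holomorphic functions solve $\zeta_t=v\zeta_x$. The operator $\mathcal L=\operatorname{div}(D^2\sigma(\nabla\mathfrak h)\nabla\,\cdot)$ has quadratic form
$$\mathcal E(\chi)=-\int\chi\,\mathcal L\chi=\pi\int\frac{|\chi_t-v\chi_x|^2}{\operatorname{Im}v},$$
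which is $\pi$ times the Dirichlet energy of this structure. Let $\mathcal G$ be the Dirichlet Green function of $-\mathcal L$ on $L$, defined by exhaustion. Then $\pi\mathcal G$ is the covariance of the Gaussian free field (GFF) on the Riemann surface $L$. Write $\langle u,\varphi\rangle=N^{-2}\sum_yu(y)\varphi(y/N)$.

**Theorem 1.** *Let $\Lambda_N$ be simple systems satisfying (A1) and (A2). For every $\varphi\in C_c(\Omega)$, the variable $\langle\bar H_N,\varphi\rangle$ converges in law, with all moments, to a centered Gaussian of variance $\iint_{L\times L}\varphi\,\mathcal G\,\varphi$.*

So $\sqrt\pi\,\bar H_N$ converges to independent Dirichlet GFFs on the components of $L$, and to zero elsewhere. The proof also allows holes with prescribed heights when the whole boundary of $L$ is frozen.

**Theorem 2.** *Let $\Lambda_N$ be arbitrary systems satisfying (A1) and (A2), and suppose that $\mathfrak p\to0$ at $\partial L$. Then the convergence in law in Theorem 1 holds for every $\varphi\in C_c(L)$.*

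### 1.2. Previous work

Theorem 1 is the conjecture of Kenyon and Okounkov [KO, K1] for uniform lozenge tilings; see also [BGG, Conjecture 11.28]. It is the simply connected $q=1$ case of Conjecture 1.12 of Gorin and Huang [GH]. We do not treat their $(q,\kappa)$-weights, nor holes whose heights are free to vary.

The strongest previous result is due to Huang [H2]. It covers simply connected polygons with $3d$ sides whose directions cycle through the three lattice directions, assuming that $L$ is connected and that no interior height is forced. Special families of domains were treated in [BF, P, BG, H1, GH, BGG]. The papers [K1, BLR, La] treat specially constructed boundaries without frozen regions, and [CLR] gives a criterion in terms of t-embeddings.

For general boundary data, the limit shape [CKP] and the local statistics [A] were known, and heights were known to fluctuate by $o(\sqrt N)$ [AG]. Theorem 1 identifies the fluctuations in that generality. In particular, the liquid region may meet a rough boundary along whole arcs.

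### 1.3. Method

Section 3 proves the loop equation by a bijection. It gives a covariance bound in every domain, which forces the Dirichlet condition at the frozen boundary. Section 4 shows that columns of the inverse Kasteleyn matrix are locally plane waves. This closes the loop equation and gives Gaussian fluctuations in the interior (Section 5). Section 6 deduces the theorems from a boundary estimate, which is proved in Section 7.

The main external input is Aggarwal's theorem on local statistics [A]. The loop equation is a static, local form of Wilson's identity for the Luby–Randall–Sinclair chain [W]; see [CF, LT] for related identities. The positivity of $2\times2$ minors used in Section 4 also underlies circle patterns [KLRR]. The corner count is an index count as in [GGT]. The Markov chain in Section 7 is the T-graph walk of [KS].

## 2. Preliminaries

Constants $C,c$ may depend on fixed compact sets and test functions. *Negligible* means $O(e^{-N^c})$. A *box* $Q$ is a ball for the norm extending the graph distance, and $Q_N=NQ\cap\mathbb T$. *Rotations* are the lattice symmetries of order three. The probability that an edge $e$ is covered is $p_e$.

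**Monotonicity.** The height functions of a system form a distributive lattice. We use the following standard consequences.

- The FKG inequality holds, also on sublattices.
- $H$ increases stochastically with the prescribed values.
- Two ordered height functions are joined by raising one vertex at a time.
- In a system of diameter $n$, $\mathbb P(|\bar H(y)|>a)\le2e^{-ca^2/n}$ [CEP].

In particular $\Gamma(o,y):=\mathbb E\,\bar H(o)\bar H(y)\ge0$.

**Reduced systems.** Suppose that $H(y)$ is deterministic for some $y\in\Lambda$. In the maximal height function $y$ cannot be raised, so one of the constraints $H(y)\le H(y')+c$ with $y'\sim y$ is an equality. Then $H(y')$ is deterministic too. Iterating cannot produce a cycle, so we reach $\Lambda^c$. The same argument applies to the minimal height function.

Thus deterministic heights are forced along chains of deterministic vertices attached to $\Lambda^c$. After deleting these vertices, a simple system splits into independent *reduced* systems: simple, connected, and with no deterministic height.

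**Dimers.** For a reduced system, let $G$ be the graph whose vertices are the triangles touching $\Lambda$ and whose edges are dual to the edges touching $\Lambda$. Its bounded faces are the hexagons around the vertices of $\Lambda$, and its perfect matchings are the tilings. Every hexagon can be flipped in some tiling, so every edge lies in a perfect matching. Hence $G-\{b,w\}$ has a perfect matching for any two vertices of opposite colours [LP, Theorem 4.1.1].

We label a horizontal edge, the black triangle above it and the white triangle below it by the midpoint $s$ of the edge. The endpoints of the edge are $l$ and $r$. The apexes of the two triangles are $\top$ and $\bot$. Put
$$s_\pm=s+(\pm\tfrac12,-1),\qquad s_0=s+(0,-2),\qquad \square\Phi(s)=\Phi(\top)+\Phi(\bot)-\Phi(l)-\Phi(r).$$
The white triangle $s$ has black neighbours $s,s_-,s_+$, and $s_0$ is the black triangle opposite to it across $\bot$. We use the Kasteleyn operator
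$$(Kf)(s)=f(s_-)+f(s_+)-f(s),$$
omitting terms for edges not in $G$. For distinct edges $e_0=(b_0,w_0)$ and $e=(b,w)$, Kasteleyn theory [K2] gives
$$\operatorname{Cov}(\nabla_{e_0}H,\nabla_eH)=-K^{-1}(b,w_0)K^{-1}(b_0,w).\tag{2.1}$$
We call $u$ a *product* of $f$ and $g$ in a region if there $Kf=0$, $gK=0$ and $\nabla_eu=f(b)g(w)$.

**Local limits.** Put $\psi_z(x,t)=z^{x-t/2}(1+z)^t$ and $\xi_z(x,t)=x+vt$. The ergodic Gibbs measure $\mu_z$ of complex slope $z$ has the following inverse Kasteleyn matrix, where $d=b-w$ [KOS, K2]:
$$K_z^{-1}(b,w)=\frac1{2\pi i}\int_{\bar z}^z\psi_\zeta(d)\frac{d\zeta}\zeta=\frac1\pi\operatorname{Im}\frac{\psi_z(d)}{\xi_z(d)}+O\Big(\frac{|\psi_z(d)|}{|d|^2}\Big).\tag{2.2}$$
The path crosses $(0,\infty)$ if $d$ has negative second coordinate, and $(-\infty,0)$ otherwise. In particular
$$K_z^{-1}(s_\pm,s)=p_\pm,\qquad K_z^{-1}(s_0,s)=\mathsf V:=\pi^{-1}\operatorname{Im}v .$$

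**Theorem A** ([CKP], [A]). *Consider systems on $Q_N$ whose boundary values, rescaled by $N$, converge uniformly. The rescaled height function converges in probability to the minimizer of $\int_Q\sigma$ with the limiting boundary values. If $y_N/N$ tends to an interior liquid point with complex slope $z$, then the tiling seen from $y_N$ converges locally to $\mu_z$.*

By conditioning outside a box, the last statement also holds for $\Lambda_N$ at points of $L$.

**Lemma 1.** *Consider a sequence of reduced systems.*

(i) *If they converge locally to $\mu_z$, then $K^{-1}\to K_z^{-1}$ entrywise.*

(ii) *If $p_e\ge c>0$ for all edges within distance $r_n\to\infty$ of the origin, then a subsequence converges locally to some $\mu_z$.*

*Proof.* (i) Let $f_n=K_n^{-1}(\cdot,w_0)$ and $f=K_z^{-1}(\cdot,w_0)$. By (2.1),
$$f_n(b)K_n^{-1}(b_0,w)\to f(b)K_z^{-1}(b_0,w)\qquad(b\sim w,\ b_0\sim w_0).$$
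For distant $w$, (2.2) shows that $K_z^{-1}(b_0,w)\neq0$ for some $b_0\sim w_0$, and that $f$ vanishes on at most one neighbour of $w$. Comparing ratios at neighbouring points gives $f_n=c_n(f+o(1))$ pointwise outside a fixed ball.

Sum $Kf_n=\delta_{w_0}$ against $1/\psi_z$ over a larger ball. Only boundary terms survive on the left, so $c_n\to1$. Finally, $K(f_n-f)=0$ determines $f_n-f$ in the ball from its values on a row below the ball.

(ii) Superimpose two independent tilings. Given the loops, each contributes an independent sign to the height difference. Hence $\operatorname{Var}(H(y)-H(0))\le C|y|$. Along a subsequence, $r_n^{-1}(H(r_n\cdot)-H(0))$ therefore converges in probability, uniformly on a box, to a deterministic function with all densities at least $c$. Condition on the boundary of the box and apply Theorem A. ∎

**The linearized equation.** The sine rule gives $\nabla\sigma=(\frac12\log|z|-\log|1+z|,\ \log|z|)$. For any smooth $h$ with liquid slopes it follows that $\operatorname{div}\nabla\sigma(\nabla h)=(\partial_t-v\partial_x)\log z$. Multiply by $v/\pi$, take imaginary parts, and use $z\,dv/dz=\frac14-v^2$. This gives
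$$\mathsf V\operatorname{div}\nabla\sigma(\nabla h)=h_{tt}-\tfrac14h_{xx}+\partial_x\mathsf V.$$
Let $\mathbf v$ be the gradient of $\mathsf V$ with respect to the slope, evaluated at $\nabla\mathfrak h$. Linearizing at $\mathfrak h$ yields
$$\mathsf V\mathcal L\Psi=\Psi_{tt}-\tfrac14\Psi_{xx}+\partial_x(\mathbf v\cdot\nabla\Psi).\tag{2.3}$$

## 3. The loop equation

Consider any system, with $Z$ height functions. For $y\in\Lambda$, let $\mathcal B_y$ be the set of functions $H$ with the prescribed boundary values such that:

- $H$ is half-integer at $y$ and integer elsewhere;
- $\nabla_eH=\frac12$ on the four slanted edges at $y$;
- $\nabla_eH\in\{0,1\}$ on all edges not containing $y$.

These are the tilings with a *bowtie* removed, namely the two triangles with apex $y$. For $o\in\Lambda$ define
$$V(y)=\frac{|\mathcal B_y|}Z,\qquad D_o(y)=\frac1Z\sum_{H\in\mathcal B_y}\big(H(o)-\mathbb EH(o)\big),$$
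and set both to zero off $\Lambda$.

**Lemma 2 (loop equation).** *For every horizontal edge $s=[l,r]$,*
$$D_o(l)-D_o(r)-\square\Gamma(o,\cdot)(s)=\tfrac12V(o)\mathbf 1_{o\in s}-\kappa(s),\qquad \kappa(s)\ge0 .\tag{3.1}$$
*If $l,r\in\Lambda$, then $\kappa(s)=0$ and $\square\,\mathbb EH(s)=V(l)-V(r)$. If $l,r\notin\Lambda$, then $\kappa(s)=\Gamma(o,\top)+\Gamma(o,\bot)$.*

*Proof.* The last case is immediate, so assume that $s$ touches $\Lambda$. We have $\square H(s)=\mathbf 1_{A^+}-\mathbf 1_{A^-}$, where
$$A^+=\{H(\top)=H(\bot)=H(r)=H(l)+1\},\quad A^-=\{H(\top)=H(\bot)=H(l)=H(r)-1\}.$$
Let $O$ be the set of integer functions that satisfy all constraints except that $\nabla_sH=2$.

If $l\in\Lambda$, lowering $H(l)$ by $\frac12$ is a bijection $\mathcal B_l\to A^+\sqcup O$. If $r\in\Lambda$, raising $H(r)$ by $\frac12$ is a bijection $\mathcal B_r\to A^-\sqcup O$. Write $[S]=Z^{-1}\sum_{H\in S}(H(o)-\mathbb EH(o))$. The two bijections give, respectively,
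$$D_o(l)=[A^+]+[O]+\tfrac12V(o)\mathbf 1_{o=l},\qquad D_o(r)=[A^-]+[O]-\tfrac12V(o)\mathbf 1_{o=r}.$$
For $l,r\in\Lambda$, subtracting proves (3.1) with $\kappa=0$, and counting proves the identity for $\mathbb EH$.

If $l\notin\Lambda$, then $\kappa=[A^+]+[O]$. Each of these two sets prescribes values at $\top,\bot,r$ at least as large as those of any height function. So $\kappa\ge0$ by monotonicity. The case $r\notin\Lambda$ is symmetric. ∎

**Sliding.** Let $H\in\mathcal B_y$, and follow the horizontal line through $y$ in both directions until it reaches $\Lambda^c$. Some increment on this segment is less than $1$, since otherwise the prescribed values at its ends would differ by too much. The bijections above slide the bowtie to the nearest such edge, where it disappears. This maps $\mathcal B_y$ to height functions. It changes heights by at most $1$, and only between $y$ and that edge. In a system of diameter $n$ the map is at most $Cn$-to-one, so $V\le Cn$.

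Write $V_1=V,V_2,V_3$ for the three rotated versions of $V$. Let $\partial^*\Lambda$ be the set of $y\in\Lambda$ lying in a triangle whose other two vertices are outside $\Lambda$.

For simple systems, passing to the reduced component of $y$ does not change $V_i(y)$, because the forcing chains avoid $y$. In that component, join the two triangles of the bowtie by an extra edge of infinitesimal weight, with Kasteleyn sign $+$. For the white triangle $s$ with apex $y$, and $e_0$ away from $y$, this gives
$$V(y)=K^{-1}(s_0,s),\qquad \frac1Z\sum_{\mathcal B_y}(\nabla_{e_0}H-\mathbb E\nabla_{e_0}H)=-K^{-1}(s_0,w_0)K^{-1}(b_0,s).\tag{3.2}$$
Applying (2.1) to the two edges $e,e'$ at $y$ in the third direction gives
$$V_i(y)V_j(y)=|\operatorname{Cov}(\nabla_eH,\nabla_{e'}H)|\le\min(p_e,p_{e'})\qquad(i\ne j).\tag{3.3}$$

**Corollary 3.** *In any system, for every horizontal line $\ell$,*
$$\sum_{y\in\ell}\Gamma(o,y)\le V(o)\Big(1+\max_\Lambda t-t(o)\Big),\qquad \sum_{y\in\partial^*\Lambda}\Gamma(o,y)\le\sum_iV_i(o).\tag{3.4}$$
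*In a simple system of diameter $n$, for all $k<\infty$,*
$$\sum_y\Gamma(o,y)\le Cn^2\min_iV_i(o)\le Cn^2\min_{e\ni o}\sqrt{p_e},\qquad \Big\|\sum_ya_y\bar H(y)\Big\|_{L^k}\le C_kn^2\max|a_y|.\tag{3.5}$$

*Proof.* Let $U(t)$ be the sum of $\Gamma(o,\cdot)$ over the line at height $t$. Summing (3.1) over that line gives
$$2U(t)-U(t+1)-U(t-1)\le V(o)\mathbf 1_{t=t(o)}.$$
Comparison with the one-dimensional Green function proves the first bound. Summing (3.1) over all $s$ gives $\sum\kappa=V(o)$; this and its rotations prove the second bound. The first part of (3.5) follows from (3.4) and (3.3).

For the moments, reveal the vertices one at a time, each adjacent to a known vertex. Every conditioned system is simple. So the Doob martingale has increments at most $Cn^2\max|a_y|$, and remaining conditional variance at most $Cn^4\max|a_y|^2$. The John–Nirenberg inequality for martingales gives the claim. ∎

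## 4. Columns of $K^{-1}$ are locally plane waves

Systems in this section are reduced. We sometimes give the edges of $G$ generic positive weights close to $1$. Since every $G-\{b,w\}$ has a perfect matching, all entries of $K^{-1}$ are then nonzero.

Let $f$ be a nowhere vanishing function on the black vertices. A corner of a white triangle $w$, between two edges $(w,b)$ and $(w,b')$ of $G$, is *marked* if $K(w,b)f(b)$ and $K(w,b')f(b')$ have the same sign.

Call a pair of white vertices *admissible* if both lie on the outer face, or if they have a common neighbour $b_0$ such that $b_0$ and its neighbours all have degree three.

**Lemma 4.** (i) *If $Kf$ is supported on an admissible pair, then every vertex of $\Lambda$ at distance more than two from the pair carries exactly one marked corner.*

(ii) *Let $f=K^{-1}(\cdot,w_0)$, where all vertices of $w_0$ lie in $\Lambda$. Then every vertex of $\Lambda$ carries exactly one marked corner, and exactly one marked corner lies outside $\Lambda$.*

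*Proof.* The product of the six entries of $K$ around a hexagon is positive. So each vertex of $\Lambda$ carries one or three marked corners. If $\Lambda$ carries at most $|\Lambda|+1$ in total, each vertex must carry exactly one.

Where $Kf=0$, a white vertex of degree three has one marked corner, and one of degree two has none. By Euler's formula there are $|\Lambda|-1$ white vertices of degree three. It therefore suffices to show that the sources add at most two marked corners at vertices of $\Lambda$.

A source on the outer face adds at most one. For a pair with common neighbour $b_0$, change the sign of $f(b_0)$ if necessary, so that at most one neighbour of $b_0$ has three marked corners. This affects only corners at the vertices of $b_0$, and proves (i).

In (ii), the terms $K(w_0,b)f(b)$ are edge probabilities, so $w_0$ has three marked corners. The total number is then exactly $|\Lambda|+1$. ∎

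We say that a pair $(w,w')$ has *rank two* at a white triangle if $K^{-1}(\cdot,w)$ and $K^{-1}(\cdot,w')$ are linearly independent on its neighbours.

**Lemma 5.** *Suppose that reduced systems converge locally to $\mu_z$. Let $(w_n,w_n')$ be admissible pairs that tend to infinity and have rank two at a fixed white triangle. Then any nonzero linear combinations $f_n$ of $K^{-1}(\cdot,w_n)$ and $K^{-1}(\cdot,w_n')$ satisfy, pointwise,*
$$f_n=\operatorname{Re}(\alpha_n\psi_z)+o(|\alpha_n|),\qquad\alpha_n\in\mathbb C\setminus\{0\}.$$
*In particular, the pair eventually has rank two at every fixed white triangle. The same holds with the colours exchanged and $\psi_z$ replaced by $1/\psi_z$.*

*Proof.* **A growth bound.** Let $b_1,b_2$ be two neighbours of the fixed triangle, and let $G'=G-\{b_1,b_2,w_n,w_n'\}$. A cycle of $G'$ encloses both or neither of $b_1,b_2$, and both or neither of $w_n,w_n'$. So all perfect matchings of $G'$ have the same Kasteleyn sign. The corresponding $2\times2$ minor of $K^{-1}$ therefore has absolute value $Z(G')/Z$, where $Z(G')$ counts these matchings.

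For an edge $(b,w)$ of $G'$, the $3\times3$ minor obtained by adding $b$ and $w$ has absolute value at most $Z(G'-\{b,w\})/Z\le Z(G')/Z$. Choose a basis $F_1,F_2$ of the span with $F_i(b_j)=\delta_{ij}$. The ratio of the two minors is a Schur complement, and $|K^{-1}(b,w)|\le1$. Hence
$$|F_1(b)K^{-1}(b_1,w)+F_2(b)K^{-1}(b_2,w)|\le2 .$$

Apply this to two neighbours $w$ of a distant $b$, and use Lemma 1(i) and (2.2). The values of $\psi_z$ at two neighbours of a triangle are linearly independent over $\mathbb R$. Solving the resulting $2\times2$ system gives
$$\limsup_n|F_i(b)|\le C|b|\,|\psi_z(b)|.$$
The remaining values are bounded because $KF_i=0$.

Normalize $f_n$ by $f_n(b_1)^2+f_n(b_2)^2=1$, and take a subsequential limit $f\neq0$. Then $Kf=0$, and $f/|\psi_z|$ grows at most linearly. Its Fourier transform is supported on the two zeros of the symbol, which correspond to $z$ and $\bar z$. Hence $f=\operatorname{Re}(P\psi_z)$ with $P$ affine, and $Kf=0$ forces $P=\alpha+\alpha'\xi_z$.

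**Excluding linear growth.** Perturb the weights and the coefficients so slightly that the limit is unchanged and $f_n$ vanishes nowhere. The black triangles form a triangular lattice. Give each rightward step of this lattice the value $1$ if $f_n$ changes sign along it, and $0$ otherwise.

This one-form is closed on each face $(s_-,s,s_+)$, because $f_n(s)$ cannot be opposite in sign to both $f_n(s_\pm)$. It is closed on each face $(s_-,s_0,s_+)$, because otherwise $\bot(s)$ would carry three marked corners, contrary to Lemma 4(i). So its sum around any fixed contour vanishes for large $n$.

Suppose $\alpha'\ne0$, and put $F=f_n+i\operatorname{Im}(P\psi_z)$. Along a rightward step $\psi_z$ is multiplied by $z$, $1+z$ or $z/(1+z)$. So on a large fixed contour, for large $n$, each rightward step increases $\arg F$ by an angle in $(0,\pi)$. There the one-form is the increment of $\lfloor\frac1\pi\arg F+\frac12\rfloor$. Its sum is twice the winding number of $P$, which is $\pm2$. This contradiction shows that $\alpha'=0$. ∎

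By compactness, Lemma 5 holds uniformly once the local statistics are close enough to some $\mu_z$, with $z$ in a compact set, and the sources are far enough away. In particular, rank two propagates along paths of such points.

**An energy identity.** For later use, let the horizontal edges have weights $\lambda(s)$, so that $Kf=0$ reads $\lambda(s)f(s)=f(s_-)+f(s_+)$. Horizontal increments of a product then carry the factor $\lambda(s)$. Put
$$\Delta_f\Phi(s)=f(s_-)\big(\Phi(r)-\Phi(\bot)\big)+f(s_+)\big(\Phi(l)-\Phi(\bot)\big),\qquad T(s)=f(s)f(s_0)-f(s_-)f(s_+).$$
If $Kf(s)=0$, then for every $\Phi$,
$$\lambda(s)\square\Phi(s)=\frac{f(s_-)}{f(s)}\big(\Phi(\top)-\Phi(l)\big)+\frac{f(s_+)}{f(s)}\big(\Phi(\top)-\Phi(r)\big)-\frac{\Delta_f\Phi(s)}{f(s)}.\tag{4.1}$$
The first term for $s_+$, the second term for $s_-$ and the third term for $s$ add up to
$$\frac{T(s)}{f(s_-)f(s_+)f(s)}\,\Delta_f\Phi(s).\tag{4.2}$$
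If $u$ is a product of $f$ and $g$, then $\Delta_fu=0$ and $\Delta_f(u^2)(s)=\lambda(s) f(s_-)f(s_+)f(s)g(s)^2$. For $\Phi=u^2$ all denominators in (4.1) cancel, and (4.2) becomes
$$J(s)=\lambda(s)T(s)g(s)^2.$$

For $f=\operatorname{Re}(\alpha\psi_z)$ one computes $T(s)=|\alpha\psi_z(s_-)|^2(\operatorname{Im}z)^2/|1+z|^2$. So wherever Lemma 5 applies,
$$T(s)\ge c\big(f(s_-)^2+f(s_+)^2+f(s_0)^2\big).\tag{4.3}$$
On the white triangle $s$, this implies $J\ge c|\nabla u|^2$ and $|f(s_0)g(s)|\le C|\nabla u|$.

Sum (4.1) against a cutoff $\eta$ supported away from $\Lambda^c$. If (4.3) holds where $\eta$ varies, we get
$$\sum\eta J=\sum\eta\lambda\,\square(u^2)+O\Big(\sum|\nabla\eta|\,|u|\,|\nabla u|\Big),\tag{4.4}$$
where the factors in the error term are maxima over bounded neighbourhoods.

**Lemma 6.** *Let $U'\Subset U$ be bounded open sets. Let $u$ be a product in $NU$ with $f$ satisfying (4.3). Then*
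$$\sum_{NU'}|\nabla u|^2\le C\Big(N^{-2}\sum_{NU}|u|\Big)^2.$$

*Proof.* Take $\eta=\theta^6$, where $\theta$ is a smooth cutoff at scale $N$ equal to $1$ on $NU'$. Normalize $L^p$ norms by $N^{-2}$. Summation by parts and Cauchy–Schwarz in (4.4) give
$$\sum|\nabla(\theta^3u)|^2\le C(\|\theta^2u\|_2+\|u\|_1)^2.$$
The term $\|u\|_1$ absorbs the discretization error $O(N^{-6}\sum u^2)$. By Sobolev's inequality, $\|\theta^3u\|_4^2$ obeys the same bound. By Hölder's inequality, $\|\theta^2u\|_2\le\|\theta^3u\|_4^{2/3}\|u\|_1^{1/3}$. Hence $\|\theta^2u\|_2\le C\|u\|_1$, and the lemma follows. ∎

## 5. Fluctuations in the interior

In this section $\Lambda_N$ need not be simple. Fix a box $Q\subset L$. A height function $\beta$ on the $2$-neighbourhood of $Q_N$ is *typical* if $|\beta-N\mathfrak h(\cdot/N)|\le\epsilon_NN$ outside $Q_N$. We let $\epsilon_N\to0$ so slowly that $H_N$ is typical, even for $\epsilon_N/2$, except with negligible probability. Let $\mathbb E^\beta$ and $V^\beta$ refer to the system on $Q_N$ with boundary values $\beta$.

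**Lemma 7.** *Let $\beta\le\beta'$ be typical. Put*
$$u=\mathbb E^{\beta'}H-\mathbb E^\beta H\ge0,\qquad D=V^{\beta'}-V^\beta,\qquad \bar u=N^{-2}\sum_{Q_N}u.$$
*For $Q'\Subset\operatorname{int}Q$ and $\phi\in C_c^\infty(\operatorname{int}Q)$, uniformly in $\beta,\beta'$,*
$$\Big(\sum_{NQ'}|\nabla u|^2\Big)^{1/2}+\frac1N\sum_{NQ'}|D|\le C\bar u,\tag{5.1}$$
$$\frac1N\sum_y\phi(y/N)D(y)+\langle u,\operatorname{div}(\phi\mathbf v)\rangle=o(\bar u).\tag{5.2}$$

*Proof.* Pass from $\beta$ to $\beta'$ by raising one vertex at a time. All intermediate functions are typical, and $\bar u$ is additive. So we may assume that they differ at a single vertex $y_0$ adjacent to $Q_N$.

In the simple system $Q_N\cup\{y_0\}$, the height $H(y_0)$ takes two values. It is determined by $\nabla_{e_0}H$, where $e_0=(b_0,w_0)$ joins $y_0$ to a prescribed vertex. Work in the reduced component that contains the bulk of $Q_N$. If $y_0$ is not in it, then $u=D=0$ in the bulk. Otherwise, (2.1) and (3.2) show that $u$ is a product of $f=K^{-1}(\cdot,w_0)$ and a multiple $g$ of $K^{-1}(b_0,\cdot)$, and that $D(y)=f(s_0)g(s)$.

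The vertex $w_0$ is on the outer face. We need a partner for it. Suppose that $f$ is not identically zero on two neighbours $b_1,b_2$ of a white triangle in the bulk. We claim that $(w_0,w')$ has rank two there for some white $w'$ of degree two.

If not, a nontrivial combination of $K^{-1}(b_1,\cdot)$ and $K^{-1}(b_2,\cdot)$ vanishes at all white vertices of degree two. Extended by zero, it is a finitely supported solution of $\tilde gK=c_1\delta_{b_1}+c_2\delta_{b_2}$ on the whole lattice. Then the trinomial symbol of $K$ divides a nonzero polynomial with at most two terms. Their Newton polygons make this impossible, which proves the claim.

So Lemma 5 applies. Either $f$ vanishes throughout the bulk, or it is close to a plane wave near every point of the bulk. The same holds for $g$. Now (5.1) follows from Lemma 6 and $|D|\le C|\nabla u|$.

For exact waves $f=\operatorname{Re}(\alpha\psi_z)$ and $g=\operatorname{Re}(\gamma/\psi_z)$,
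$$2f(b)g(w)=\operatorname{Re}\big(\alpha\gamma\,\psi_z(b-w)\big)+\operatorname{Re}\Big(\alpha\bar\gamma\,\psi_z(b-w)\,\psi_z(w)/\overline{\psi_z(w)}\Big).$$
By (2.2), the first term is a directional derivative of $K_z^{-1}(b,w)$ in $z$. Its contributions to $D$ and $\nabla u$ therefore satisfy $D=\mathbf v\cdot\nabla u$ exactly. The second term oscillates in $w$ by a nontrivial character.

So on a window of side $k$, the sum of $D-\mathbf v\cdot\nabla u$ is at most $(C/k+o(1))\sum|\nabla u|$ in absolute value. Sum over windows, use (5.1), and let $N\to\infty$ and then $k\to\infty$. Summation by parts gives (5.2). ∎

We now transfer this to $\Lambda_N$. Let $y\in NQ'$. By sliding, atypical configurations make a negligible contribution to $V(y)$ and $D_o(y)$. A typical configuration in $\mathcal B_y$ slides to a height function without leaving $Q_N$, since $\mathfrak h_x<1$. Hence $V(y)=\mathbb EV^H(y)$ up to a negligible error. Theorem A, Lemma 1 and (3.3) give
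$$V_i(y)=\mathsf V_i(y/N)+o(1)\ \text{ locally uniformly in }L,\qquad \min_i\mathsf V_i\le\sqrt{\mathfrak p},\tag{5.3}$$
where the $\mathsf V_i$ are the rotated versions of $\mathsf V$.

Likewise, for $o\notin Q_N$, $D_o(y)=\operatorname{Cov}(H(o),V^H(y))$ up to a negligible error. Put $Y=H(o)-\min H(o)+1$, so that $1\le Y\le CN$. By FKG, the law of $H$ biased by $Y$ dominates the original law. So there is an ordered coupling $\beta\le\beta'$ of the two laws, and
$$\operatorname{Cov}(H(o),F(H))=\mathbb EY\cdot\mathbb E[F(\beta')-F(\beta)]$$
for every $F$. Averaging Lemma 7 over this coupling, we find:

> **(M)** Up to negligible errors, (5.1) and (5.2) hold for $u=\Gamma(o,\cdot)$ and $D=D_o$, uniformly in $o\notin Q_N$.

**Proposition 8.** *If $o_N/N\to o\in L$ and $\chi\in C_c^\infty(L)$, then $\langle\Gamma(o_N,\cdot),-\mathcal L\chi\rangle\to\chi(o)$.*

*Proof.* By (3.4) and (5.3), the rescaled functions $\Gamma(o_N,\cdot)$ converge along a subsequence to a finite measure $\Psi\ge0$ that charges no horizontal line. In particular $\Psi$ has no atom at $o$.

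Sum (3.1) against $\phi(s/N)$, where $\phi\in C_c^\infty(L)$ is constant near $o$. After summation by parts, $D_{o_N}$ appears only on the support of $\nabla\phi$. There we apply (M), using a partition of unity. By (2.3), the limit is the distributional identity
$$(-\mathsf V\mathcal L\Psi)(\phi)=\mathsf V(o)\phi(o).$$
Thus $\Psi$ is a nonnegative $\mathcal L$-harmonic function on $L\setminus\{o\}$. By Bôcher's theorem in a conformal coordinate, $-\mathcal L\Psi=c\,\delta_o$. The displayed identity gives $c=1$. ∎

**Proposition 9.** *For $\chi\in C_c^\infty(L)$, the variable $X=\langle\bar H_N,-\mathcal L\chi\rangle$ converges in law to a centered Gaussian of variance $\mathcal E(\chi)$.*

*Proof.* For small $r$, write $\chi=\sum_k\chi_k$ with $O(r^{-2})$ terms. Each $\chi_k$ is supported inside a box $Q^k\subset L$ of radius $r$, with $|\chi_k|\le C$ and $|\mathcal L\chi_k|\le Cr^{-2}$. Let $X_k=\langle\bar H_N,-\mathcal L\chi_k\rangle$, and let $\mathbb E_k$ be conditional expectation given the heights outside $Q_N^k$.

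We first show that $\mathbb E_kX_k\to0$ in $L^2$. In the setting of Lemma 7, Lemma 2 gives $\square u=D(l)-D(r)$. Sum this against $\chi_k/\mathsf V$ and use (5.2) and (2.3). The result is $\langle u,\mathcal L\chi_k\rangle=o(\bar u)$.

Put $S=\mathbb E_k\langle\bar H,\mathbf 1_{Q^k}\rangle$. We have shown that, for some $\delta_N\to0$, both $\delta_NS\pm\mathbb E_kX_k$ are increasing on the sublattice of typical configurations. By FKG their covariance there is nonnegative. So $\operatorname{Var}\mathbb E_kX_k\le\delta_N^2\operatorname{Var}S+o(1)$, which tends to $0$ by (3.4) and (5.3).

Now put $\Delta_k=X-\mathbb E_kX$ and $\Delta_k'=X_k-\mathbb E_kX_k$. Applied in the box, (3.5) gives $\|\Delta_k\|_4\le Cr^2$ and $\|\Delta_k'\|_2\le C$. Proposition 8, applied to the conditioned systems, and dominated convergence give
$$\mathbb E_k[\Delta_k\Delta_k']\to a_k:=-\int\chi_k\,\mathcal L\chi=O(r^2)$$
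in $L^1$. Expanding $e^{i\tau X}$ around $\mathbb E_kX$, we obtain
$$\mathbb E[X_ke^{i\tau X}]=i\tau a_k\,\mathbb Ee^{i\tau X}+O(r^4)+o(1).$$
Sum over $k$, and let $N\to\infty$ and then $r\to0$. Since $X$ is bounded in $L^2$, every limiting characteristic function solves $F'(\tau)=-\tau\mathcal E(\chi)F(\tau)$. ∎

## 6. Proofs of the theorems

By (3.4), its rotations and (5.3), we can pass to a subsequence along which
$$\operatorname{Cov}(\langle\bar H,\varphi\rangle,\langle\bar H,\varphi'\rangle)\to\int\varphi'\,\mathcal C\varphi\qquad\text{for all }\varphi,\varphi'\in C_c^\infty(L).$$
The same estimates and Proposition 8 show that, on $L$,
$$|\mathcal C\varphi|\le C\|\varphi\|_\infty\min\Big(\sqrt{\mathfrak p},\ \mathsf V\cdot\big(\sup_\Omega t-t\big)\Big),\qquad-\mathcal L\,\mathcal C\varphi=\varphi .\tag{6.1}$$
For $\varphi\ge0$, the function $\mathcal C\varphi\ge0$ dominates the Green potentials of an exhaustion. So $\mathcal G$ is finite.

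Put $\mathcal R(\varphi,\varphi')=\int\varphi'(\mathcal C-\mathcal G)\varphi$. The variational formula for $\mathcal G$ gives
$$\inf_{\chi\in C_c^\infty(L)}\ \lim_N\operatorname{Var}\langle\bar H,\varphi+\mathcal L\chi\rangle=\mathcal R(\varphi,\varphi).$$
So $\mathcal R$ is positive semidefinite. If $\mathcal R=0$, then Proposition 9 gives the required convergence in law for $\varphi\in C_c^\infty(L)$, and (3.4) extends it to $C_c(L)$.

By the maximum principle, if $\mathcal C\varphi\to0$ at the boundary of a component of $L$, then $\mathcal C\varphi=\mathcal G\varphi$ on that component. Together with (6.1), this **proves Theorem 2**.

For Theorem 1 we need the following estimate, proved in Section 7.

**Proposition 10.** *Suppose that the systems are simple. Let $L_1$ be a component of $L$, and let $\varphi$ be a directional derivative of a function in $C_c^\infty(L_1)$. Then $\mathcal C\varphi\to0$ at $\partial L_1$.*

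Every function in $C_c^\infty(L_1)$ with integral zero is a sum of such derivatives. Hence $\mathcal R(\varphi,\varphi')=c\int\varphi\int\varphi'$ on $L_1$, for some $c\ge0$. If $\varphi\ge0$ and $\int\varphi=1$, then $\mathcal C\varphi\ge c$ throughout $L_1$.

If $\inf_{L_1}\mathfrak p=0$, then (6.1) gives $c=0$. Otherwise $L_1$ is closed in $\Omega$, so $L_1=\Omega$ and $\mathsf V$ is bounded. Then (6.1) near the top of $\Omega$ gives $c=0$. Thus $\mathcal R$ vanishes on each component. By Cauchy–Schwarz it vanishes identically.

Finally, let $\varphi\in C_c(\Omega)$. By (A2), the edge probabilities converge weakly to the densities. Since $\min_i\sqrt{p_i}$ is concave, (3.5) gives
$$\limsup\operatorname{Var}\langle\bar H,\varphi\rangle\le C\|\varphi\|_\infty\int|\varphi|\sqrt{\mathfrak p}.$$
So $\varphi$ can be approximated in variance by functions in $C_c^\infty(L)$. Moments converge by (3.5). The limit does not depend on the subsequence. This **proves Theorem 1**. ∎

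## 7. The boundary estimate

We prove Proposition 10 by a length–area argument. Near the boundary there is no a priori ellipticity. We first bound an energy that may be degenerate, and then show that it is nondegenerate wherever the covariance is not small.

By a partition of unity, assume that $\varphi$ is a derivative, in a lattice direction, of a function supported in a box $Q^1$. We may assume that the concentric dilates $Q^j$, by factors $j\le7$, lie in $L_1$. Replace $\Lambda_N$ by its reduced component $\Lambda$ containing $Q_N^7$. This does not change the covariances below.

### Step 1. Averaged bounds

For an edge $e=(b_0,w_0)$ in $Q_N^1$, put
$$u_e(y)=N\operatorname{Cov}(\nabla_eH,\bar H(y)),\qquad D^i_e(y)=NV_i(y)\big(\mathbb E[\nabla_eH\mid\mathcal B^i_y]-\mathbb E\nabla_eH\big).$$
Here the first expectation in $D^i_e$ is the uniform average over bowtie configurations in direction $i$. By Lemma 2, the $i$-th rotated version of
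$$\square u_e(s)=D_e(l)-D_e(r)\tag{7.1}$$
holds for $l,r\in\Lambda$ away from $e$.

Write $\mathbf P$ and $\mathbf E$ for the uniform choice of $e$. For $y\notin Q_N^2$, (M) and (3.5) give, up to negligible errors,
$$\big(\mathbf E\,u_e(y)^2\big)^{1/2}\le CN^{-2}\sum_{o\in Q_N^2}\Gamma(o,y)\le C\min_iV_i(y)\le C\min_{e'\ni y}\sqrt{p_{e'}}.\tag{7.2}$$
With (3.4) and (5.3), this gives
$$\sum_{y\in\partial^*\Lambda}\mathbf E|u_e(y)|\le C.\tag{7.3}$$

Superimpose independent uniform tilings with and without the bowtie at $y$. They differ by one path and some loops. Exchanging the loops couples the two laws so that the heights differ by at most $1$. Apply (5.1) in $Q^2$, comparing each of the two height functions with their minimum. This gives $\mathbf E|D_e^i(y)|\le CV_i(y)$ for $y\notin Q_N^3$. By (7.2), (3.3) and Cauchy–Schwarz,
$$\mathbf E\,|u_e(y)D_e^i(y)|^{1/2}\le C.\tag{7.4}$$

Away from $e$, the function $u_e$ is a product of $f=K^{-1}(\cdot,w_0)$ and $g=-NK^{-1}(b_0,\cdot)$. Pair $w_0$ with another neighbour $w_0'$ of $b_0$. By Lemma 1 and (2.2), this pair has rank two at a large fixed distance from $e$. By Lemma 5, rank two and (4.3) propagate to the $N$-dilate of every compact subset of $L_1\setminus Q^1$, uniformly in $e$.

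Fix $M\ge1$. Let $\mathcal A$ be the set of $e$ with $\sum_{Q_N^7\setminus Q_N^2}|u_e|\le MN^2$. By (7.2), $\mathbf P(\mathcal A^c)\le C/M$. For $e\in\mathcal A$, Lemma 6 gives $\sum_{Q_N^6\setminus Q_N^3}|\nabla u_e|\le CMN$. Averaging over concentric contours, we find one between $Q_N^3$ and $\partial Q_N^4$ on which $|u_e|\le CM$.

### Step 2. An energy bound up to the boundary

Fix $N$ and $e\in\mathcal A$. Perturb the edge weights generically, so that $f$ vanishes nowhere. The perturbation is chosen after $N$ and can be arbitrarily small. So it preserves (4.3) wherever that holds with $f\ne0$, and it changes $u_e$ negligibly. Call the perturbed function $u$.

By Lemma 4(ii), exactly one marked corner lies outside $\Lambda$. Rotate the lattice so that it is the apex of its white triangle $s_*$. Change the gauge so that slanted edges have weight $1$. We may assume $|\lambda-1|\le N^{-3}$.

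Each white triangle $s\ne w_0$ of degree three has one marked vertex $m_s$, and
$$\Delta_f\Phi(s)=c_s\big(\mathsf P\Phi(m_s)-\Phi(m_s)\big).$$
Here $\mathsf P\Phi(m_s)$ is a convex combination of the values at the other two vertices of $s$, and $c_s$ has the sign of $f(s_-)f(s_+)f(s)$. By Lemma 4(ii), $\mathsf P$ defines a Markov chain on $\Lambda$, stopped on $\Lambda^c$ and at the vertices of $w_0$. The function $u$ is harmonic for this chain.

*The chain stops almost surely.* Consider the $|\Lambda|-2$ equations $\Delta_f\Phi(s)=0$, for $\Phi$ supported in $\Lambda$. If a solution is constant on $w_0$, its increments have the form $|K(w,b)|f(b)\tilde g(w)$ with $\tilde gK=0$ everywhere. Then $\tilde g=0$ and $\Phi=0$. So the solution space has dimension at most two, and the equations are linearly independent. A stationary measure on a closed class would give a linear relation among them, so there is no closed class.

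The maximum principle now gives $|u|\le CM$ outside the contour of Step 1.

Let $\Phi\ge0$ be supported in $\Lambda\setminus Q_N^3$. Sum (4.1) over the horizontal edges of $G$, and regroup as in (4.2). White triangles of degree two have $\Delta_f\Phi=0$. Also, $\square\Phi$ sums to zero over the whole lattice and is nonnegative on the omitted edges. Therefore, for large $N$,
$$\sum_s\nu(s)(\mathsf P\Phi-\Phi)(m_s)+B(\Phi)\le\max\Phi,\tag{7.5}$$
where $s$ runs over white triangles of degree three other than $w_0$, and
$$\nu(s)=\frac{c_s\,T^\circ(s)}{f(s_-)f(s_+)f(s)},\qquad T^\circ(s)=f(s)f(s_0)\mathbf 1_{\bot\in\Lambda}-f(s_-)f(s_+),$$
$$B(\Phi)=\sum_{s:\,l\notin\Lambda}\frac{f(s_-)}{f(s)}\Phi(\top)+\sum_{s:\,r\notin\Lambda}\frac{f(s_+)}{f(s)}\Phi(\top).$$
The sums in $B$ are over horizontal edges of $G$, and terms for missing edges are zero.

We record the signs. Every term of $B$ is nonnegative, because no base corner outside $\Lambda$ is marked. The sign of $\nu$ is that of $T^\circ$. At the exceptional triangle, $\nu(s_*)=-\lambda(s_*)$. From now on put
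$$J(s)=\nu(s)(\mathsf Pu^2-u^2)(m_s)=\lambda(s)T^\circ(s)g(s)^2.$$

To bound the negative part of $J$, run the chain from $y$ until it leaves $\Lambda\setminus Q_N^4$. Let $\Phi(y)$ be the expected sum of $\mathbf 1_{\nu<0}(\mathsf Pu^2-u^2)$ along the way. Since $u$ is a bounded martingale along the chain, $0\le\Phi\le CM^2$. In (7.5):

- a triangle with $m_s\in\Lambda\setminus Q_N^4$ contributes $J(s)^-$;
- a triangle with $m_s\in Q_N^4$ contributes a nonnegative amount, since (4.3) holds near $\partial Q_N^4$;
- the triangle $s_*$ contributes at least $-CM^2$.

Also $|J(s_*)|\le CM^2$. Hence $\sum J^-\le CM^2$ outside $Q_N^4$.

Next sum (4.1) for $u^2$ against a smooth cutoff $\eta$ that vanishes near $Q_N^4$ and equals $1$ outside $Q_N^5$. Regroup as in (4.4) where $\eta$ varies, and as in (7.5) elsewhere. The bounds of Step 1 give $\sum\eta J+B(u^2)\le CM^2$. Combining the two estimates,
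$$\sum_{s\text{ outside }Q_N^5}|J(s)|+B(u^2)\le CM^2.\tag{7.6}$$

Set $u=0$ for $e\notin\mathcal A$, and put $\mathfrak m(y)=\mathbf E|u(y)|$. Define the *defect* $\mathfrak d(y)$ as the $\mathbf E$-average of the sum of $|u(y)|\mathbf 1_{y\in\partial^*\Lambda}$ and all terms of (7.6) attached to triangles touching $y$. By (7.3) and (7.6),
$$\sum_{y\notin Q_N^6}\mathfrak d(y)\le CM^2.\tag{7.7}$$

### Step 3. Small defect excludes jumps

**Lemma 11.** *If $y_N\notin Q_N^7$ and $\mathfrak d(y_N+\cdot)\to0$ pointwise, then $\mathfrak m(y_N+\cdot)-\mathfrak m(y_N)\to0$ pointwise.*

*Proof.* On a white triangle $s$, let $\omega_\pm$ be the increments of $u$ along its slanted sides, and $\rho=\omega_-+\omega_+$ the increment along its base. On edges of $G$ we have $\omega_\pm=f(s_\pm)g(s)$. For $s$ in $G$ put
$$q(s)=\frac{f(s_+)}{f(s_-)+f(s_+)}\in\mathbb R\cup\{\infty\},$$
omitting missing edges.

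Seen from $y_N$, the set $\Lambda$, the rotation and the fields $u$, $q$, $u_eD_e^i$ are tight under $\mathbf P$, by (7.4). By Skorokhod's theorem we may assume that they converge almost surely along a subsequence, and that all defect terms tend to zero. It suffices to prove that the limit $|u|$ is almost surely constant.

The limit $u$ is bounded. It vanishes on every triangle that does not have degree three. We claim that
$$\omega_\pm(s)\ne0\ \Longrightarrow\ q(s_\pm)=q(s).\tag{7.8}$$
Take the plus sign, so that $q(s)=\omega_+/\rho$. If $\bot\in\Lambda$, then before passing to the limit
$$J(s)=\omega_+\big[\lambda(s_+)(1-q(s_+))\rho-\lambda(s)\omega_-\big].$$
So $J(s)\to0$ gives (7.8), including the case $\rho=0$, where both values are $\infty$. If $\bot\notin\Lambda$, then $J(s)=-\lambda(s)\omega_-\omega_+$, and $B(u^2)$ contains the term $\lambda(s_+)(1-q(s_+))\omega_+^2$. Both tend to zero, so $q(s)=q(s_+)=1$. The minus sign is symmetric.

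Put $s^\pm=s+(\pm\frac12,1)$. Adding increments around the black triangle $s$ gives $\rho(s)=\omega_+(s^-)+\omega_-(s^+)$. By (7.8), for each finite $a$ the bounded function $\rho_a=\rho\,\mathbf 1_{q=a}$ satisfies
$$\rho_a(s)=a\,\rho_a(s^-)+(1-a)\,\rho_a(s^+)$$
on the whole lattice.

If $a\ne0,1$, the symbol of this equation vanishes on the unit torus only at $(1,1)$. So $\rho_a$ is constant, and the constant is zero because $u$ is bounded. The functions $\rho_0$ and $\rho_1$ are each invariant in one slanted direction. Where $q=\infty$ we have $\rho=0$, and (7.8) shows that $\omega_+\mathbf 1_{q=\infty}$ is horizontally invariant.

These three functions have disjoint supports, while lattice lines in different directions meet. So at most one of them is nonzero. It follows that $u$ is constant along one lattice direction.

Rotate so that $u=u(t)$. On a line with $u(t)\neq0$, (7.1) says that the limit of $u_eD_e$ is an arithmetic progression with difference $-u(t)[u(t+1)+u(t-1)-2u(t)]$. By (7.4) and Fatou's lemma, its absolute value almost surely does not tend to infinity along any lattice line. So the second difference of $u$ vanishes wherever $u\neq0$. Thus $|u|$ is convex and bounded, hence constant. ∎

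Fix $\delta>0$. Suppose that, in addition, $\mathfrak m(y_N)\ge\delta$ in Lemma 11. By (7.2), all edge probabilities are then at least $c\delta^2$ on balls of diverging radius around $y_N$. So Lemma 1(ii) and Lemma 5 apply.

By compactness, there are $k$, $\epsilon>0$ and $C'$ such that the following holds for large $N$.

> **(R)** Let $y\notin Q_N^7$ satisfy $\mathfrak m(y)\ge\delta$ and $\sum_{|y'-y|\le k}\mathfrak d(y')\le\epsilon$. Let $e\in\mathcal A$, and suppose that $(w_0,w_0')$ has rank two at a white triangle touching $y$. Then at all white triangles within distance two of $y$, the pair has rank two and $|\nabla u|^2\le C'J$.

By (7.7), the number of vertices that violate the defect condition is bounded uniformly in $N$.

### Step 4. Length and area

Let $\Psi=\mathcal C\varphi$. Suppose, for a contradiction, that $S=\{|\Psi|>\delta_0\}\cap L_1$ is not relatively compact in $L_1$ for some $\delta_0>0$.

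Then there are $x_0\in\partial L_1$ and $b>0$ such that $S$ contains paths from points arbitrarily near $x_0$ to distance $b$ from $x_0$. This is clear if some component of $S$ is not relatively compact. Otherwise every component meets $Q^1$ by the maximum principle, and any accumulation point of $S$ on $\partial L_1$ will do. By (6.1) and the continuity of $\mathfrak p$, we have $x_0\in\partial\Omega$. Decrease $b$ so that $2b<\operatorname{dist}(x_0,Q^7)$.

Put $\Psi_N(y)=\operatorname{Cov}(\langle\bar H,\varphi\rangle,\bar H(y))$. Summation by parts, (7.2) and $\mathbf P(\mathcal A^c)\le C/M$ give, outside $Q_N^7$,
$$|\Psi_N(y)|\le C\,\mathbf E|u_e(y)|+o(1)\le C\mathfrak m(y)+CM^{-1/2}+o(1).$$
Choose $M$ and then $\delta$ so that, for large $N$, $|\Psi_N(y)|\ge\delta_0/2$ implies $\mathfrak m(y)\ge2\delta$. By (M) and Rellich's theorem, $\Psi_N(N\cdot)\to\Psi$ in $L^2_{\rm loc}(L_1\setminus Q^1)$.

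By (A1), choose $y_N^0\notin\Lambda_N$ with $y_N^0/N\to x_0$. Fix $0<a<b$. Consider the lattice circles around $y_N^0$, in graph distance, with radii $r\in[aN,bN]$. Each of them meets $\Lambda^c$, where $\mathfrak m=0$, because $\Lambda^c$ is connected and infinite.

All but $o(N)$ of these circles have two further properties. They contain no vertex that violates the defect condition. They also contain a vertex with $\mathfrak m\ge2\delta$ in the $N$-dilate of a fixed compact subset of $S$. At that vertex the pair has rank two for every $e$, by Step 1.

Follow such a circle from that vertex until $\mathfrak m$ first drops below $\delta$. Property (R) applies successively along the arc $\gamma_r$ so traversed. Hence
$$\delta\le\mathbf E\sum_{\gamma_r}|\nabla u|\le C''\Big(r\sum_{y\in\gamma_r}\mathfrak d(y)\Big)^{1/2},$$
with $C''$ independent of $a$ and $N$. Square, divide by $r$, sum over these radii and use (7.7). Letting $N\to\infty$, we find that $\log(b/a)$ is bounded independently of $a$. This is false for small $a$, which proves Proposition 10. ∎

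## References

[A] A. Aggarwal, Universality for lozenge tiling local statistics, *Ann. of Math.* 198 (2023), 881–1012.

[AG] A. Aggarwal, V. Gorin, Gaussian unitary ensemble in random lozenge tilings, *Probab. Theory Related Fields* 184 (2022).

[BF] A. Borodin, P. Ferrari, Anisotropic growth of random surfaces in 2+1 dimensions, *Comm. Math. Phys.* 325 (2014).

[BG] A. Bufetov, V. Gorin, Fourier transform on high-dimensional unitary groups with applications to random tilings, *Duke Math. J.* 168 (2019).

[BGG] G. Borot, V. Gorin, A. Guionnet, Macroscopic asymptotics in discrete beta-ensembles and random tilings, arXiv:2601.16377.

[BLR] N. Berestycki, B. Laslier, G. Ray, Dimers and imaginary geometry, *Ann. Probab.* 48 (2020).

[CEP] H. Cohn, N. Elkies, J. Propp, Local statistics for random domino tilings of the Aztec diamond, *Duke Math. J.* 85 (1996).

[CF] S. Chhita, P. Ferrari, A combinatorial identity for the speed of growth in an anisotropic KPZ model, *Ann. Inst. Henri Poincaré D* 4 (2017).

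[CKP] H. Cohn, R. Kenyon, J. Propp, A variational principle for domino tilings, *J. Amer. Math. Soc.* 14 (2001).

[CLR] D. Chelkak, B. Laslier, M. Russkikh, Bipartite dimer model: perfect t-embeddings and Lorentz-minimal surfaces, arXiv:2109.06272.

[DS] D. De Silva, O. Savin, Minimizers of convex functionals arising in random surfaces, *Duke Math. J.* 151 (2010).

[GGT] S. Gortler, C. Gotsman, D. Thurston, Discrete one-forms on meshes and applications to 3D mesh parameterization, *Comput. Aided Geom. Design* 23 (2006).

[GH] V. Gorin, J. Huang, Dynamical loop equation, *Ann. Probab.* 52 (2024); arXiv:2205.15785.

[H1] J. Huang, Height fluctuations of random lozenge tilings through nonintersecting random walks, arXiv:2011.01751.

[H2] J. Huang, Height fluctuation for lozenge tilings of polygons, arXiv:2609.04789.

[K1] R. Kenyon, Height fluctuations in the honeycomb dimer model, *Comm. Math. Phys.* 281 (2008).

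[K2] R. Kenyon, Lectures on dimers, in *Statistical Mechanics*, IAS/Park City Math. Ser. 16 (2009).

[KLRR] R. Kenyon, W. Y. Lam, S. Ramassamy, M. Russkikh, Dimers and circle patterns, *Ann. Sci. Éc. Norm. Supér.* 55 (2022).

[KO] R. Kenyon, A. Okounkov, Limit shapes and the complex Burgers equation, *Acta Math.* 199 (2007).

[KOS] R. Kenyon, A. Okounkov, S. Sheffield, Dimers and amoebae, *Ann. of Math.* 163 (2006).

[KS] R. Kenyon, S. Sheffield, Dimers, tilings and trees, *J. Combin. Theory Ser. B* 92 (2004).

[La] B. Laslier, Central limit theorem for lozenge tilings with curved limit shape, arXiv:2102.05544.

[LP] L. Lovász, M. Plummer, *Matching Theory*, North-Holland, 1986.

[LT] B. Laslier, F. Toninelli, Lozenge tiling dynamics and convergence to the hydrodynamic equation, *Comm. Math. Phys.* 358 (2018).

[P] L. Petrov, Asymptotics of uniformly random lozenge tilings of polygons. Gaussian free field, *Ann. Probab.* 43 (2015).

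[W] D. B. Wilson, Mixing times of lozenge tiling and card shuffling Markov chains, *Ann. Appl. Probab.* 14 (2004).
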